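\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor,mdframed,enumerate}
\usepackage[colorlinks=true,linkcolor=red!50!black,citecolor=green!40!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=lightgray!40,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}
\newenvironment{tbox}[1]{\begin{mdframed}\noindent\textbf{#1}}{\end{mdframed}}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Omgt}{\widetilde{\Omega}}
\newcommand{\Tht}{\widetilde{\Theta}}
\newcommand{\eps}{\varepsilon}
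\newcommand{\opt}{\mathrm{opt}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\Find}{\mathsf{Find}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\distMP}{\mathcal{D}_{\mathsf{MP}}}
\newcommand{\distSC}{\mathcal{D}_{\mathsf{SC}}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Bin}{B^{\mathrm{in}}}
\newcommand{\Bout}{B^{\mathrm{out}}}
\newcommand{\hBin}{\widehat{B}^{\mathrm{in}}}
\newcommand{\Ustar}{U^{\star}}
\newcommand{\sol}{\mathsf{SOL}}
\newcommand{\nb}{\bar{n}}
\allowdisplaybreaks

\title{Tight Pass-Space-Approximation Tradeoff\\ for the Streaming Set Cover Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much memory is needed to approximate set cover in $p$ passes over a stream of $m\ge n$ subsets of an $n$-element universe, when running time is unrestricted.

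Our main result is that for $\lceil p/2\rceil+1\le\alpha\ll n^{1/(p+1)}$, the space complexity of finding an $\alpha$-approximate cover is
\[
\Tht\Big(m\alpha\cdot\big(n/\alpha^{p+1}\big)^{1/\lceil p/2\rceil}\Big).
\]
For polylogarithmic $\alpha$ this is $\Tht(mn^{1/\lceil p/2\rceil})$. In particular, a two-pass algorithm must store essentially its whole input. The best previous lower bound, due to Assadi and Sundaresan (STOC 2026), had exponent $1/p$. We also obtain tight bounds for estimating the size of an optimal cover, and for constant $p$ both lower bounds hold even when the sets arrive in random order. Together with the construction of Assadi (PODS 2017), this gives the space complexity $\Tht(mn^{1/\min\{\lfloor\alpha\rfloor,\lceil p/2\rceil\}})$ for every constant $p$ and every non-integer constant $\alpha>1$.
\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of the \emph{set cover} problem consists of $m$ subsets of $[n]$, and the task is to cover $[n]$ with as few of them as possible. In polynomial time the best approximation ratio is about $\ln n$, unless $\mathsf{P}=\mathsf{NP}$~\cite{Johnson74,DS14}. When the input is too large to store, memory becomes the main constraint. In the \emph{streaming set cover} problem of Saha and Getoor~\cite{SG09}, an algorithm reads the sets one at a time, in $p$ passes, and aims to use far fewer than the $mn$ bits that describe the instance. There are three resources to trade against each other: the number of passes $p$, the space, and the approximation ratio $\alpha$.

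The tradeoff is understood when one resource is fixed. With $\Ot(n)$ space, the best ratio is roughly $n^{1/(p+1)}$~\cite{ER14,CW16}. With one pass and $\alpha\ll\sqrt n$, finding a cover takes $\Tht(mn/\alpha)$ space and estimating its size takes $\Tht(mn/\alpha^2)$ space~\cite{AKL16}. With polylogarithmically many passes, Assadi~\cite{Assadi17} proved a lower bound of $\Omgt(mn^{1/\alpha})$ for $\alpha=o(\log n/\log\log n)$, extending a bound of Nisan~\cite{Nisan02}. For integer $\alpha$, he matched it with an $(\alpha+\eps)$-approximation in $2\alpha+1$ passes, which refines the element sampling algorithms of~\cite{DIMV14,HIMV16}.

The bound of~\cite{Assadi17} does not become stronger when the algorithm has fewer passes. Har-Peled et al.~\cite{HIMV16} conjectured that space $mn^{\delta}$ requires $\Omega(1/\delta)$ passes. Assadi and Sundaresan~\cite{AS26} recently proved this, with a lower bound of
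\begin{equation}\label{eq:AS}
\Omgt\Big(\frac m\alpha\cdot\Big(\frac n\alpha\Big)^{1/p}\Big)
\end{equation}
for $\alpha\ll n^{1/(p+1)}$. They also showed that this much space suffices for estimation in $O(p)$ passes, so~\eqref{eq:AS} is optimal up to a constant factor in $p$. That constant sits in the exponent, and for each $p\ge2$ it leaves a polynomial gap in the space. For example, the space needed for a logarithmic approximation in two passes was only known to lie between $m\sqrt n$ and $mn$.

The gap has a concrete source. Each iteration of a sampling algorithm spends one pass choosing sets from their traces on a sample, and another pass finding out what the chosen sets actually cover. Can these two passes be merged? More generally, what is the space complexity for a given $p$ and $\alpha$? We answer both questions.

\subsection{Our Contributions}\label{sec:results}

Throughout, $m\ge n$. Our main result identifies the space complexity up to polylogarithmic factors.

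\begin{result}[Main result, formalized as Theorems~\ref{thm:lower} and~\ref{thm:upper}]\label{res:find}
There is a constant $C$ such that for every $p\ge 1$ and $\lceil p/2\rceil+1\le\alpha\le\frac1{Cp}(n/\ln m)^{1/(p+1)}$, the space complexity of finding an $\alpha$-approximate set cover in $p$ passes is
\[
\Tht\Big(m\alpha\cdot\big(n/\alpha^{p+1}\big)^{1/\lceil p/2\rceil}\Big).
\]
\end{result}

So the two passes of an iteration cannot be merged. For polylogarithmic $\alpha$ the answer is $\Tht(mn^{1/\lceil p/2\rceil})$, and $2r$ passes are no better than $2r-1$. The upper limit on $\alpha$ is the same as in~\cite{AS26} and is close to necessary, because $\Ot(n)$ space suffices for $\alpha=(p+1)n^{1/(p+1)}$~\cite{CW16}.

Estimating the optimal value is easier than finding a cover, and its complexity has two regimes.

\begin{result}[Formalized as Theorems~\ref{thm:lower} and~\ref{thm:upper}]\label{res:est}
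For constant $p$ and the same range of $\alpha$, the space complexity of estimating the optimal value within a factor $\alpha$ in $p$ passes is
\[
\Tht\Big(m\cdot\min\Big\{n/\alpha^{p+1},\ \alpha\cdot\big(n/\alpha^{p+2}\big)^{1/\lceil p/2\rceil}\Big\}\Big).
\]
For constant $p$, both this lower bound and that of Result~\ref{res:find} hold on random arrival streams.
\end{result}

Table~\ref{tab:compare} compares these bounds with~\eqref{eq:AS}, which was proved for adversarial order. The new contribution is the lower bounds. The matching algorithms are careful schedules of known thresholding and sampling steps~\cite{CW16,HIMV16,AKL16,Assadi17,AS26}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Passes & Lower bound of~\cite{AS26} & Estimating (tight) & Finding (tight)\\
\hline
1 & $n/\alpha^2$ & $n/\alpha^2$ & $n/\alpha$\\
2 & $n^{1/2}/\alpha^{3/2}$ & $n/\alpha^3$ & $n/\alpha^2$\\
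3 & $n^{1/3}/\alpha^{4/3}$ & $\min\{n/\alpha^4,\ n^{1/2}/\alpha^{3/2}\}$ & $n^{1/2}/\alpha$\\
4 & $n^{1/4}/\alpha^{5/4}$ & $\min\{n/\alpha^5,\ n^{1/2}/\alpha^{2}\}$ & $n^{1/2}/\alpha^{3/2}$\\
\hline
\end{tabular}
\caption{Space divided by $m$, up to polylogarithmic factors. The first row is due to~\cite{AKL16}.}\label{tab:compare}
\end{table}

When $\alpha$ is below $\lceil p/2\rceil$, the obstruction of~\cite{Assadi17} takes over. The two obstructions together account for the whole complexity.

\begin{result}[Formalized as Corollary~\ref{cor:const}]\label{res:const}
For constant $p$ and any constant $\alpha\ge1$ other than the integers $2,\ldots,\lceil p/2\rceil$, both finding and estimating have space complexity
$\Tht\big(mn^{1/\min\{\lfloor\alpha\rfloor,\lceil p/2\rceil\}}\big)$.
\end{result}

In particular, for a constant integer $\alpha$ and a small constant $\eps>0$, an $(\alpha+\eps)$-approximation in the $\Ot(mn^{1/\alpha})$ space of~\cite{Assadi17} takes exactly $2\alpha-1$ passes.

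\begin{remark}\label{rem:gaps}
Some boundary cases are not settled here. At the integers $\alpha\in\{2,\ldots,\lceil p/2\rceil\}$, the matching algorithm has ratio $\alpha+\eps$, as in~\cite{Assadi17}. A polylogarithmic window of ratios around $n^{1/(p+1)}$ is not covered. When $p$ grows with $n$, the estimation bounds match only after changing $\alpha$ by a factor $p^{O(1)}$, and the random order bounds lose factors of $p^{O(p)}$.
\end{remark}

\subsection{Technical Overview}\label{sec:overview}

We start from the layered instances of~\cite{AS26}. The sets are arranged in layers $0,1,\ldots,p$, which arrive in reverse order. Each layer has many \emph{nodes}, each node owns a public random \emph{region} of the universe, and a set is a union of regions with some elements removed. A hidden path $v_0,v_1,\ldots$ picks one node per layer. The sets along the path leave uncovered only a part of the intersection of its regions, which shrinks from layer to layer.

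Suppose the regions of layer $\ell$ have density $1/a_\ell$. To keep the approximation gap, a set can have density only about $1/\alpha$. It can therefore hold $a_\ell/\alpha$ regions, and layer $\ell$ has about $ma_\ell/\alpha$ nodes. In~\cite{AS26}, each node stores a pointer to the next one, and the lower bound is the number of nodes in a layer. A bound of $mt$ then needs $a_\ell\approx\alpha t$ in every layer, which gives the exponent $1/p$.

In our instances no layer $\ell\ge1$ holds a pointer. Each node has a random bit for each element. On the intersection of the regions of $v_0,\ldots,v_\ell$, the bits of these nodes have odd parity, \emph{except} inside the region of $v_{\ell+1}$. The next node is visible only as the place where this parity fails. That place is a $1/a_{\ell+1}$ fraction of the intersection, so one expects to need about $a_{\ell+1}$ bits about $v_\ell$ to detect it. An algorithm that does not yet know $v_\ell$ must pay this for every node of the layer, for a total of
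\[
m\cdot a_\ell\, a_{\ell+1}/\alpha .
\]
Each shrinking factor $a_\ell$ now serves two consecutive layers. Alternating between $a_\ell\approx t$ and $a_\ell\approx\alpha$ gives a bound of $mt$ while paying for $t$ only $\lceil p/2\rceil$ times. Pointers that no single player knows were used earlier in the hidden-pointer chasing problem of Assadi, Chen and Khanna~\cite{ACK19}, where they are defined by set intersection.

There are two obstacles to making this rigorous. First, exact parities can be tested cheaply by linear sketches. We therefore erase each bit with probability $1/2$, and show by a Shearer-type inequality (Lemma~\ref{lem:erasure}) that a short message then says little about a sparse random region. Second, the inputs of the players are correlated, so standard round elimination for pointer chasing~\cite{NW93} does not apply. This is why each parity involves \emph{all} earlier layers. Leaving out any one of them makes the remaining bits independent, and in round $\ell$ we can condition on the entire input of the layers above $\ell$.

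For finding a cover, we shrink the last region until only a constant number of elements stay uncovered, and show that the output misses one of them. This follows the idea of the Trap problem of~\cite{AKL16}. For random order, we split each bit into several shares held by different sets. With good probability one share of each node on the path arrives in the right part of the stream, and the other shares can be made public. Passing to a randomly partitioned input in this way goes back to~\cite{CCM08} and is also used in~\cite{Assadi17}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} We write $[a]=\{1,\ldots,a\}$ and $\nb=n/\ln m$. The symbols $\Ot,\Omgt,\Tht$ hide polylogarithmic factors in $m$ and $n$. For a string $A$ and a set $S$ of positions, $A[S]$ is the restriction of $A$ to $S$. Mutual information, in bits, is written $\II(A:B\mid C)$, and total variation distance is written $\|\cdot\|$. We write $A\approx_\delta B$ if the laws of $A$ and $B$ are within distance $\delta$. A \emph{kernel} $\Phi$ is a randomized map, and $\Phi(Z)$ denotes either its output on $Z$ using fresh randomness or the law of that output. Appendix~\ref{app:info} lists the facts from information theory that we use.

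\paragraph{The model.} The stream consists of $m$ named subsets of $[n]$ whose union is $[n]$, and $\opt$ is the size of a smallest cover. An algorithm with space $s$ keeps $s$ bits between consecutive sets and computes its output from its final memory. In the lower bounds, its random bits are free. It \emph{$\alpha$-approximates} set cover if, with probability at least $2/3$, it outputs the names of at most $\alpha\cdot\opt$ sets that cover $[n]$. It \emph{$\alpha$-estimates} set cover if, with the same probability, it outputs a number in $[\opt,\alpha\cdot\opt]$. In a random arrival stream, one uniformly random order is used for all passes, and the success probability is also over this order.

\paragraph{Concentration bounds.} We use the Chernoff bound in the following form (see~\cite{DP09}).

\begin{proposition}\label{prop:chernoff}
Let $X$ be a sum of independent random variables in $[0,1]$. If $\EX X\ge z$, then $\PR(X\le z/2)\le e^{-z/8}$. If $\EX X\le z$, then $\PR(X\ge 3z)\le e^{-z}$.
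\end{proposition}

The next lemma is our main information-theoretic tool. Shearer's inequality~\cite{CGFS86} implies that a message about independent coordinates carries only an $\eta$ fraction of its information on a random set of density $\eta$. We need this to remain true when half of the other coordinates are revealed. It would fail if all of them were revealed, as the parity of all coordinates shows.

\begin{lemma}\label{lem:erasure}
Let $A=(A(y))_{y\in R}$ have independent coordinates, and let $M$ be jointly distributed with $A$. Let $T\subseteq R$ contain each element independently with probability $1/2$, and let $Q\subseteq R$ be a random set with $\PR(y\in Q)\le\eta$ for all $y$. If $(A,M)$, $T$ and $Q$ are mutually independent, then
\[
\II\big(M:A[Q]\ \big|\ Q,T,A[T\setminus Q]\big)\le 2\eta\cdot\II(M:A).
\]
\end{lemma}

\begin{proof}
For $y\notin S$, let $h_y(S)=\II(M:A(y)\mid A[S])$. The coordinates are independent, so $h_y$ is nondecreasing in $S$ (Fact~\ref{fact:increase}). Give each $y\in R$ an independent uniform time $\tau_y\in[0,1]$, let $T_z=\{y:\tau_y<z\}$, and realize $T$ as $T_{1/2}$. The function $\psi_y(z)=\EX\, h_y(T_z\setminus\{y\})$ is nonnegative and nondecreasing. The chain rule, applied in order of increasing time, gives
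\[
\II(M:A)=\EX\sum_y h_y(T_{\tau_y})=\sum_y\int_0^1\psi_y(z)\,dz .
\]
For fixed $Q$ and fixed times, the chain rule in the same order gives
\[
\II\big(M:A[Q]\ \big|\ A[T\setminus Q]\big)=\sum_{y\in Q}h_y\big((T\setminus Q)\cup(Q\cap T_{\tau_y})\big)\le\sum_{y\in Q}h_y\big(T_{\max\{1/2,\tau_y\}}\setminus\{y\}\big).
\]
The terms of the last sum depend only on the times, which are independent of $Q$. Its expectation is therefore at most
\[
\eta\sum_y\int_0^1\psi_y(\max\{1/2,z\})\,dz\le2\eta\sum_y\int_{1/2}^1\psi_y(z)\,dz\le2\eta\cdot\II(M:A).\qedhere
\]
\end{proof}

\subsection{Communication Complexity}\label{sec:cc}

We use protocols with $p+1$ players $P_0,\ldots,P_p$ and a shared blackboard. In each \emph{round} the players write messages of fixed length in the order $P_p,P_{p-1},\ldots,P_0$. Suppose a stream is cut into segments $p,p-1,\ldots,0$ and $P_\ell$ knows segment $\ell$. By writing down memory states, the players can simulate a $p$-pass algorithm of space $s$ in $p$ rounds and $p(p+1)s$ bits. We also need the rectangle property of protocols (see~\cite{KN97}).

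\begin{fact}\label{fact:rectangle}
Let $X$ and $Y$ be independent, and suppose each player's input is a function of $X$ alone or of $Y$ alone. Then $X$ and $Y$ remain independent conditioned on any prefix of the transcript of a deterministic protocol.
\end{fact}

\subsection{The Masked Path Problem}\label{sec:mp}

We now define the communication problem behind our lower bounds.

\begin{definition}[Layout]\label{def:layout}
A \emph{layout} consists of disjoint finite nonempty sets of \emph{nodes} $V_0,\ldots,V_{p+1}$, a \emph{region} $E_v\subseteq[n]$ for each node $v$, and a distribution on $V_{p+1}$. We require $V_0=\{v_0\}$ and $E_{v_0}=[n]$. The \emph{path} $(v_0,\ldots,v_{p+1})$ has independent nodes, where $v_\ell$ is uniform in $V_\ell$ for $\ell\in[p]$ and $v_{p+1}$ has the given distribution. The layout has \emph{width at least $N$} if
\[
\PR(y\in E_{v_{\ell+1}})\le|V_\ell|/N\qquad\text{for all $\ell\in[p]$ and $y\in[n]$.}
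\]
\end{definition}

Given a path, let $R_\ell=E_{v_0}\cap\cdots\cap E_{v_\ell}$. The \emph{depth} $d(y)$ of an element $y$ is the largest $\ell$ with $y\in R_\ell$. To \emph{mask} a string means to replace each entry by $\bot$ independently with probability $1/2$. Let $\mu$ be the law of a masked uniform bit.

\begin{tbox}{Distribution $\distMP$.} The masked path distribution of a layout.
\begin{itemize}
\item Sample the path.
\item Sample bits $x_v(y)$, for $v\in V_0\cup\cdots\cup V_p$ and $y\in[n]$, uniformly subject to
\[
x_{v_0}(y)\oplus\cdots\oplus x_{v_{d(y)}}(y)=1\qquad\text{for every $y$ with $d(y)\le p$.}
\]
\item Mask each string $x_v$ to obtain $X_v$. Player $P_\ell$ receives $X^\ell=(X_v)_{v\in V_\ell}$.
\end{itemize}
\end{tbox}

The layout is known to all players, but the path is not. We use $X^{<\ell}$, $X^{\ge\ell}$ and $X^{>\ell}$ for the inputs of the corresponding groups of players, and $G_\ell=X_{v_\ell}$ for the strings on the path. For $0\le\ell\le p$, define
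\[
W_\ell=\big(v_1,G_0[R_1],\ v_2,G_1[R_2],\ \ldots,\ v_\ell,G_{\ell-1}[R_\ell]\big),\qquad
F_\ell=\big(v_{\ell+1},\ldots,v_{p+1},\ G_\ell[R_{\ell+1}]\big).
\]
Informally, $W_\ell$ is what we concede to the players after $\ell$ rounds, and $F_\ell$ is what we claim is still hidden.

\begin{claim}\label{clm:basic}
Let $\ell\in[p]$ and $\Gamma=(W_{\ell-1},X^{>\ell})$.
\begin{enumerate}[(a)]
\item $\Gamma,X^\ell,v_\ell,\ldots,v_{p+1}$ are mutually independent, and the entries of $X^\ell$ are i.i.d.\ with law $\mu$.
\item Given $\Gamma$ and the path, the entries of $G_{\ell-1}[R_\ell]$ are i.i.d.\ with law $\mu$.
\item Given $W_\ell$, the input $X^{<\ell}$ is independent of $(X^{\ge\ell},v_{\ell+1},\ldots,v_{p+1})$.
\item $W_p$ is independent of $v_{p+1}$. Given both, the entries of $G_p[R_{p+1}]$ are i.i.d.\ with law $\mu$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix the path, and call the entries at position $y$ the \emph{column} of $y$. Different columns are independent. If $d(y)\le p$, call $G_0(y),\ldots,G_{d(y)}(y)$ the \emph{tied} entries of the column. A family of entries is i.i.d.\ with law $\mu$ as long as it omits one tied entry from each such column. Note that $W_\ell$ contains $G_j(y)$ exactly when $j<\min\{d(y),\ell\}$, and that this set of positions depends only on $v_1,\ldots,v_\ell$.

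The entries of $(W_{\ell-1},X^{\ge\ell})$ omit $G_{\min\{d(y),\ell-1\}}(y)$, which gives (a). The entries of $(W_\ell,X^{>\ell})$ omit $G_{\min\{d(y),\ell\}}(y)$, which gives (b). The entries of $(W_p,G_p[R_{p+1}])$ omit $G_{d(y)}(y)$ whenever $d(y)\le p$, which gives (d).

For (c), an entry of $X^{<\ell}$ outside $W_\ell$ is either untied or lies in a column of depth less than $\ell$. All tied entries of such a column belong to $X^{<\ell}$. So given the path, $W_\ell$ and $X^{\ge\ell}$, the law of these entries depends only on $W_\ell$.
\end{proof}

\section{The Pass-Space-Approximation Tradeoff for Set Cover}\label{sec:main}

From now on let $r=\lceil p/2\rceil$, and define
\[
\Find_p(n,\alpha)=\alpha\Big(\frac n{\alpha^{p+1}}\Big)^{1/r},\qquad
\Est_p(n,\alpha)=\min\Big\{\frac n{\alpha^{p+1}},\ \alpha\Big(\frac n{\alpha^{p+2}}\Big)^{1/r}\Big\}.
\]
Both functions are decreasing in $\alpha$.

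\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ for which the following holds. Let $p\ge1$, $\alpha\ge1$, $m\ge n\ge2$ and $\gamma=Cp\alpha$, and suppose $\gamma^{p+1}\le\nb$. Then every randomized $p$-pass algorithm
\begin{enumerate}[(i)]
\item that $\alpha$-approximates set cover uses $\Omega\big(m\cdot\Find_p(\nb,\gamma)/p^5\big)$ bits of space;
\item that $\alpha$-estimates set cover uses $\Omega\big(m\cdot\Est_p(\nb,\gamma)/p^5\big)$ bits of space.
\end{enumerate}
The same holds on random arrival streams, with $\gamma=(2p)^{Cp}\alpha$ and with $(2p)^{Cp}$ in place of $p^5$.
\end{theorem}

\begin{theorem}\label{thm:upper}
Let $1\le p\le\log n$, $m\ge n$ and $0<\beta\le n^{1/(p+1)}$. There are $p$-pass algorithms for adversarial streams that, with high probability,
\begin{enumerate}[(i)]
\item $(r+3p\beta)$-approximate set cover in $\Ot(m\cdot\Find_p(n,\beta))$ space;
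\item $(r+3p\beta)$-estimate set cover in $\Ot(m\cdot\Est_p(n,\beta))$ space.
\end{enumerate}
\end{theorem}

To obtain Results~\ref{res:find} and~\ref{res:est}, take $\beta=(\alpha-r)/(3p)$. When $\alpha\ge r+1$, the ratio $\gamma/\beta$ is $O(p^3)$, and the hypothesis of Theorem~\ref{thm:lower} forces $p\le\log n$. The exponent of $\alpha$ in $\Find_p$ lies in $[-2,-1]$, so the bounds in (i) match up to polylogarithmic factors. For constant $p$ the bounds in (ii) match as well.

Section~\ref{sec:dist} describes the hard instances, and Section~\ref{sec:mp-lower} proves a lower bound for the masked path problem. Section~\ref{sec:proof} combines them to prove Theorem~\ref{thm:lower}. Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}.

\subsection{A Hard Input Distribution for Set Cover}\label{sec:dist}

The construction has an integer parameter $q\ge1$, the number of shares of each bit. For adversarial order $q=1$, and the reader may wish to keep this case in mind. Define
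\[
k_0=q(p+1),\qquad K=\lfloor\alpha(k_0+60)\rfloor,\qquad\beta=2K,\qquad n_0=\frac{\nb}{8\cdot4^{k_0}},\qquad g=\Big\lfloor\frac m{3pq\beta}\Big\rfloor .
\]
We assume $\beta^{p+1}\le n_0$, and verify this in Section~\ref{sec:proof}. It implies $m\ge n\ge8\beta^2$, so $g\ge1$.

Next we choose the shrinking factors. For an integer $w\ge1$ and $\ell\in[p]$, let $a_\ell=\beta w$ if $\ell\equiv p\pmod2$, and $a_\ell=\beta$ otherwise. Then $a_1\cdots a_p=\beta^pw^r$. For a real number $a_{p+1}\ge1$, let
\[
\lambda=\frac{n}{4^{k_0}a_1\cdots a_{p+1}}=\frac{8n_0\ln m}{\beta^pw^ra_{p+1}} .
\]
The values of $w$ and $a_{p+1}$ depend on the problem.
\begin{itemize}
\item \emph{Finding.} Let $t=\Find_p(n_0,\beta)$ and $w=\lfloor(n_0/\beta^{p+1})^{1/r}\rfloor$, and choose $a_{p+1}$ so that $\lambda=20$. Then $\lambda a_{p+1}\ge8\beta\ln m$, and in particular $a_{p+1}\ge\beta$.
\item \emph{Estimating.} Let $t=\Est_p(n_0,\beta)$. If $n_0\ge\beta^{p+2}$, let $w=\lfloor(n_0/\beta^{p+2})^{1/r}\rfloor$ and $a_{p+1}=\beta$. Otherwise let $w=1$ and $a_{p+1}=n_0/\beta^{p+1}$. In both cases $\lambda\ge8\beta\ln m$.
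\end{itemize}
For each $\ell\in[p]$, one of $a_\ell$ and $a_{\ell+1}$ equals $\beta w$. Checking the three cases gives
\begin{equation}\label{eq:products}
a_\ell\,a_{\ell+1}\ge\beta t/2\qquad\text{for all }\ell\in[p].
\end{equation}

\begin{tbox}{Distribution $\distSC$.} A hard input distribution for set cover.
\begin{enumerate}
\item \emph{Regions.} For $\ell\in[p]$ and $i\in[g]$, pick a uniformly random function $f_{\ell,i}:[n]\to[a_\ell]$. Layer $\ell$ has a node $(\ell,i,j)$ with region $f_{\ell,i}^{-1}(j)$ for each $i\in[g]$ and $j\in[a_\ell]$. Layer $0$ has one node $v_0$, with region $[n]$.
\item \emph{Bundles.} For each $(\ell,i)$, split the nodes $(\ell,i,\cdot)$ in a fixed way into $\beta$ \emph{bundles} of $a_\ell/\beta$ nodes each. The node $v_0$ is a bundle by itself.
\item \emph{Path.} For $\ell\in[p]$, pick $v_\ell$ uniformly from layer $\ell$. Let $\theta=1$ for finding, and let $\theta$ be a uniform bit for estimating. If $\theta=0$, let $E=\emptyset$. Otherwise, put each element in $E$ independently with probability $1/a_{p+1}$. The last node is $v_{p+1}=(\theta,E)$, with region $E$. Define $R_\ell$ and $d(y)$ as in Section~\ref{sec:mp}.
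\item \emph{Bits.} For each node $v$ in layers $0,\ldots,p$, each $c\in[q]$ and each $y\in[n]$, sample a bit $x_{v,c}(y)$. The bits are uniform subject to
\[
\textstyle\bigoplus_{\ell=0}^{d(y)}\bigoplus_{c=1}^q x_{v_\ell,c}(y)=1\qquad\text{for every $y$ with $d(y)\le p$.}
\]
Mask each string $x_{v,c}$ to obtain $X_{v,c}$.
\item \emph{Sets.} For each bundle $J$ and $c\in[q]$, include the set
\[
\textstyle S_{J,c}=\bigcup_{v\in J}\{y\in E_v:X_{v,c}(y)\ne0\}.
\]
Also include $\beta$ \emph{backup sets}, the preimages of a uniformly random function $[n]\to[\beta]$. Pad with empty sets to reach $m$ sets.
\end{enumerate}
\end{tbox}

There are $q(pg\beta+1)+\beta\le m$ sets before padding, and the backup sets make the instance feasible. The $k_0$ sets $S_{J,c}$ whose bundle meets the path are called \emph{special}. The \emph{envelope} of $S_{J,c}$ is $\bigcup_{v\in J}E_v$, and any other set is its own envelope. We say that an element \emph{escapes} a collection of sets if it lies outside the envelopes of all non-special members of the collection. Finally, let
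\[
\Ustar=\{y\in R_{p+1}:X_{v_\ell,c}(y)=0\text{ for all $0\le\ell\le p$ and $c\in[q]$}\}.
\]

\begin{claim}\label{clm:structure}
Fix the names of $v_1,\ldots,v_p$, and fix $\theta$.
\begin{enumerate}[(a)]
\item The special sets cover exactly $[n]\setminus\Ustar$.
\item Fix the names of at most $K$ sets. Conditioned on $y\in R_p$, the element $y$ escapes them with probability at least $1/2$.
\end{enumerate}
\end{claim}

\begin{proof}
If $d(y)\le p$, the parity constraint gives $x_{v_\ell,c}(y)=1$ for some $\ell\le d(y)$ and some $c$. Then $y\in E_{v_\ell}$ and $X_{v_\ell,c}(y)\ne0$, so $y$ is covered. If $y\in R_{p+1}$, then $y$ lies in every $E_{v_\ell}$. The regions within a bundle are disjoint, so $y$ is covered by a special set exactly when some $X_{v_\ell,c}(y)\ne0$. This proves (a).

For (b), the event $y\in R_p$ fixes the value at $y$ of one function in each layer. A non-special bundle defined by one of these functions has an envelope that avoids $y$. Any other non-special set has $y$ in its envelope with probability at most $1/\beta$. A union bound gives $K/\beta=1/2$.
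\end{proof}

In the next two lemmas we use that, once $v_1,\ldots,v_p$ and $\theta$ are fixed, the random choices for different elements are independent. We also use that there are at most $(m+1)^K\le m^\beta$ collections of at most $K$ sets.

\begin{lemma}[Estimating]\label{lem:gap}
Fix any $v_1,\ldots,v_p$. If $\theta=0$, then $\opt\le k_0$. If $\theta=1$, then $\opt>K$ with probability at least $0.99$.
\end{lemma}

\begin{proof}
If $\theta=0$, then $\Ustar$ is empty and the special sets form a cover. Let $\theta=1$ and fix at most $K$ sets. The bits of an element of $R_{p+1}$ are unconstrained. So each element lies in $\Ustar$ and escapes the collection with probability at least $\frac12\cdot4^{-k_0}/(a_1\cdots a_{p+1})=\lambda/(2n)$. Such an element is uncovered. Hence the collection is a cover with probability at most $e^{-\lambda/2}\le m^{-4\beta}$, and a union bound finishes the proof.
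\end{proof}

\begin{lemma}[Finding]\label{lem:trap}
Fix any $v_1,\ldots,v_p$ and any $c^\star\in[q]$. Let $U'$ be the set of $y\in R_p$ with $X_{v_\ell,c}(y)=0$ for all $(\ell,c)\ne(p,c^\star)$. With probability at least $0.99$, both of the following hold:
\begin{enumerate}[(a)]
\item $\opt\le k_0+60$;
\item for every collection of at most $K$ sets, at least $\lambda a_{p+1}$ elements of $U'$ escape it.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\EX|\Ustar|=\lambda=20$, so $|\Ustar|\le60$ except with probability $e^{-20}$. Adding one backup set for each element of $\Ustar$ to the special sets gives (a).

For $y\in R_p$, the $k_0-1$ entries in the definition of $U'$ are i.i.d.\ with law $\mu$, even given all regions. This is because the constraint at $y$, if there is one, also involves $x_{v_p,c^\star}(y)$. The expected number of elements of $U'$ escaping a fixed collection is therefore at least $\frac n2\cdot4^{-(k_0-1)}/(a_1\cdots a_p)=2\lambda a_{p+1}$. By Proposition~\ref{prop:chernoff}, the number is below $\lambda a_{p+1}$ with probability at most $e^{-\lambda a_{p+1}/4}\le m^{-2\beta}$. A union bound gives (b).
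\end{proof}

\subsection{The Lower Bound for the Masked Path Problem}\label{sec:mp-lower}

We show that a short $p$-round transcript can be simulated from $W_p$ alone, and hence says almost nothing about the end of the path.

\begin{theorem}\label{thm:mp}
Fix a layout of width at least $N$, and a deterministic $p$-round protocol whose transcript $\Pi$ has $L$ bits. There is a kernel $\Phi$ such that under $\distMP$,
\[
(\Pi,W_p,F_p)\approx_\delta(\Phi(W_p),W_p,F_p),\qquad\text{where }\delta=2p\sqrt{L/N}.
\]
\end{theorem}

\begin{proof}
Let $\eps=\sqrt{L/N}$, let $\Pi_\ell$ be the transcript of the first $\ell$ rounds, and let $\Xi_\ell=(W_\ell,X^{>\ell},F_\ell)$. We prove by induction on $\ell$ that there is a kernel $\Phi_\ell$ with
\begin{equation}\label{eq:induction}
(\Pi_\ell,\Xi_\ell)\approx_{2\ell\eps}\big(\Phi_\ell(W_\ell,X^{>\ell}),\Xi_\ell\big).
\end{equation}
The case $\ell=0$ is trivial, and the case $\ell=p$ is the theorem. Fix $\ell\in[p]$ and assume~\eqref{eq:induction} for $\ell-1$.

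Let $M$ be $\Pi_{\ell-1}$ followed by the messages of $P_p,\ldots,P_\ell$ in round $\ell$. It is a function of $(\Pi_{\ell-1},X^{\ge\ell})$. Let $\Mt$ be the same function applied to $(\Phi_{\ell-1}(W_{\ell-1},X^{\ge\ell}),X^{\ge\ell})$. Since $\Xi_\ell$ is a function of $\Xi_{\ell-1}$, the induction hypothesis gives
\begin{equation}\label{eq:ideal}
(M,\Xi_\ell)\approx_{2(\ell-1)\eps}(\Mt,\Xi_\ell).
\end{equation}
Write $\Gamma=(W_{\ell-1},X^{>\ell})$ and $\mathbf v=(v_\ell,\ldots,v_{p+1})$. The string $\Mt$ has at most $L$ bits and is generated from $(\Gamma,X^\ell)$ and fresh randomness. By Claim~\ref{clm:basic}(a), the triple $(\Gamma,X^\ell,\Mt)$ is independent of $\mathbf v$.

We next describe how the lower layers depend on $X^\ell$. Let
\[
A=G_\ell[R_\ell],\qquad B=G_{\ell-1}[R_\ell],\qquad Q=R_{\ell+1},\qquad\Bin=B[Q],\qquad\Bout=B[R_\ell\setminus Q].
\]
For $y\in R_\ell$, the symbols $G_0(y),\ldots,G_{\ell-2}(y)$ are part of $\Gamma$. Using them, define a kernel $\Lambda_y$ on $\{0,1,\bot\}$. On input $z$, it outputs $\bot$ with probability $1/2$, without looking at $z$. Otherwise it outputs
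\[
1\oplus G_0(y)\oplus\cdots\oplus G_{\ell-2}(y)\oplus z
\]
if none of these symbols is $\bot$, and a uniform bit if one of them is. If $z$ has law $\mu$, then so does $\Lambda_y(z)$.

Given $(\Gamma,X^\ell,\mathbf v,\Mt)$, the entries of $B$ are independent. For $y\in R_\ell\setminus Q$, which has depth exactly $\ell$, the entry $B(y)$ has law $\Lambda_y(A(y))$. For $y\in Q$, its law depends only on $(\Gamma,\mathbf v,A(y))$. Put $Z=(\Gamma,\mathbf v,\Bout)$.

\begin{claim}\label{clm:info}
$\II(\Mt:A[Q]\mid Z)\le2\eps^2$.
\end{claim}

\begin{proof}
Let $T\subseteq R_\ell$ contain each element independently with probability $1/2$, and use membership in $T$ as the first coin of $\Lambda_y$. Then $\Bout$ is generated from $(\Gamma,\mathbf v,T,A[T\setminus Q])$ and fresh randomness. Thus
\begin{align*}
\II(\Mt:A[Q]\mid Z)&\le\II(\Mt,\Bout:A[Q]\mid\Gamma,\mathbf v)\tag{chain rule}\\
&\le\II(\Mt,T,A[T\setminus Q]:A[Q]\mid\Gamma,\mathbf v)\tag{data processing}\\
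&=\II(\Mt:A[Q]\mid\Gamma,\mathbf v,T,A[T\setminus Q]),
\end{align*}
where the last step holds because $A[Q]$ is independent of $(T,A[T\setminus Q])$ given $(\Gamma,\mathbf v)$.

Now condition on $(\Gamma,v_\ell)$. The coordinates of $A$ are independent, and $(A,\Mt)$, $T$ and $(v_{\ell+1},\ldots,v_{p+1})$ are mutually independent. The set $Q$ is determined by $v_{\ell+1}$ and contains each element with probability at most $|V_\ell|/N$. By Lemma~\ref{lem:erasure}, the last expression is at most $(2|V_\ell|/N)\cdot\II(\Mt:A\mid\Gamma,v_\ell)$. Finally, $v_\ell$ is uniform and independent of $(\Gamma,X^\ell,\Mt)$, so by Fact~\ref{fact:increase},
\[
\II(\Mt:A\mid\Gamma,v_\ell)\le\frac1{|V_\ell|}\sum_{v\in V_\ell}\II(\Mt:X_v\mid\Gamma)\le\frac{\II(\Mt:X^\ell\mid\Gamma)}{|V_\ell|}\le\frac L{|V_\ell|}.\qedhere
\]
\end{proof}

Claim~\ref{clm:info} conditions on $Q$, so it does not yet say that $Q$ itself is hidden. To prove that, we compare with an experiment in which $Q$ plays no role.

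\begin{claim}\label{clm:kernel}
There is a kernel $\Psi$ with $(\Mt,\Xi_\ell)\approx_{2\eps}(\Psi(W_\ell,X^{>\ell}),\Xi_\ell)$.
\end{claim}

\begin{proof}
For $y\in Q$, sample $\hBin(y)$ from $\Lambda_y(A(y))$ with fresh randomness, and let $\widehat B=(\Bout,\hBin)$. Then $\widehat B$ is obtained by applying $\Lambda_y$ at \emph{every} $y\in R_\ell$. Hence $(\Mt,\Gamma,v_\ell,\widehat B)$ is independent of $(v_{\ell+1},\ldots,v_{p+1})$. Let $\Psi(\Gamma,v_\ell,b)$ be the law of $\Mt$ given $\Gamma$, $v_\ell$ and $\widehat B=b$. By this independence, $\Psi(\Gamma,v_\ell,\widehat B)$ is also the law of $\Mt$ given $(Z,\hBin)$.

Given $(Z,A[Q])$, each of $\Bin$ and $\hBin$ is independent of $\Mt$. Claim~\ref{clm:info} therefore gives
\[
\II(\Mt:A[Q],\Bin\mid Z)\le2\eps^2\qquad\text{and}\qquad\II(\Mt:\hBin\mid Z)\le2\eps^2 .
\]
The variables $(Z,A[Q],\Bin)$ and $\Xi_\ell$ determine each other. Write $\nu_Z$ and $\nu_{\Xi_\ell}$ for the laws of $\Mt$ given $Z$ and given $\Xi_\ell$. Pinsker's inequality (Fact~\ref{fact:pinsker}) yields
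\[
\EX\,\|\nu_{\Xi_\ell}-\nu_Z\|\le\eps\qquad\text{and}\qquad\EX\,\|\nu_Z-\Psi(\Gamma,v_\ell,\widehat B)\|\le\eps .
\]
Given $(\Gamma,\mathbf v)$, both $B$ and $\widehat B$ have i.i.d.\ entries with law $\mu$. For $B$ this is Claim~\ref{clm:basic}(b), and for $\widehat B$ it holds because $\Lambda_y$ preserves $\mu$. So $(Z,\Bin)$ and $(Z,\hBin)$ have the same law, and we may replace $\widehat B$ by $B$ in the second inequality. The triangle inequality gives $\EX\,\|\nu_{\Xi_\ell}-\Psi(\Gamma,v_\ell,B)\|\le2\eps$. This is the claim, since $(\Gamma,v_\ell,B)$ is $(W_\ell,X^{>\ell})$.
\end{proof}

By~\eqref{eq:ideal} and Claim~\ref{clm:kernel},
\begin{equation}\label{eq:half}
(M,\Xi_\ell)\approx_{2\ell\eps}(\Psi(W_\ell,X^{>\ell}),\Xi_\ell).
\end{equation}
It remains to add the messages of $P_{\ell-1},\ldots,P_0$ in round $\ell$, which are a function of $(M,X^{<\ell})$. By Claim~\ref{clm:basic}(c) and Fact~\ref{fact:rectangle}, the input $X^{<\ell}$ is independent of $(X^{\ge\ell},v_{\ell+1},\ldots,v_{p+1})$ given $(M,W_\ell)$. The law of $\Pi_\ell$ given $(M,\Xi_\ell)$ is therefore a kernel applied to $(M,W_\ell)$. Extend this kernel arbitrarily to arguments of probability zero, and apply it to both sides of~\eqref{eq:half}. This proves~\eqref{eq:induction} for $\ell$.
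\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:proof}

We treat the two arrival orders together. An \emph{arrangement} $\sigma$ assigns the name of each set to one of the segments $p,p-1,\ldots,0$, and orders the names within each segment. It is chosen independently of the instance.

A bundle $J$ of layer $\ell$ is \emph{good} if some set $S_{J,c}$ is assigned to segment $\ell$. The smallest such $c$ is the \emph{private share} of $J$ and of its nodes. A node is good if its bundle is, and the path is good if $v_0,\ldots,v_p$ are. Let $\phi(\sigma)$ be the sum, over $\ell=0,\ldots,p$, of the fraction of bundles of layer $\ell$ that are not good. The path is good with probability at least $1-\phi(\sigma)$.

\begin{lemma}\label{lem:reduction}
There is an absolute constant $c_0>0$ for which the following holds. Fix $\sigma$ with $\phi(\sigma)\le1/2$, and a $p$-pass algorithm with space $s\le c_0\,mt/(p^5q)$. On $\distSC$ arranged by $\sigma$, and conditioned on the path being good, the algorithm succeeds with probability at most $0.52$. This holds for both finding and estimating.
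\end{lemma}

\begin{proof}
Condition throughout on the path being good. Let the public randomness $\mathcal R$ consist of the random functions, the coins of the algorithm, and the bits and masks of all non-private shares. This includes every share of a node that is not good. For a good node $v$, let $x_v=\bigoplus_cx_{v,c}$, and let $X_v$ be $x_v$ masked at the same positions as the private share of $v$.

The parity constraints involve only the strings $x_v$ of good nodes. So $\mathcal R$ is independent of the path, and given $\mathcal R$, the path and the strings $X_v$ follow $\distMP$. The layout consists of the good nodes, together with the distribution of $v_{p+1}=(\theta,E)$.

For $\ell\in[p]$, layer $\ell$ has at least $ga_\ell/2$ good nodes, and each element lies in exactly $g$ regions of the layer. Hence $\PR(y\in E_{v_\ell})\le2/a_\ell$, and this also holds for $\ell=p+1$. By~\eqref{eq:products}, the layout has width at least
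\[
\frac g4\cdot\min_{\ell\in[p]}a_\ell a_{\ell+1}\ge\frac{g\beta t}8\ge\frac{mt}{48pq}=:N .
\]

Player $P_\ell$ can construct every set in segment $\ell$. Such a set is either determined by $\mathcal R$ or is the private share of a good bundle of layer $\ell$. In the latter case, the player recovers the masked private share of each node $v$ by adding the public shares to the unmasked entries of $X_v$. Thus, for each value of $\mathcal R$, the algorithm yields a deterministic $p$-round protocol of $L=p(p+1)s$ bits whose transcript determines the output.

For small enough $c_0$ we have $2p\sqrt{L/N}\le0.01$. Apply Theorem~\ref{thm:mp} for each value of $\mathcal R$. Up to an error of $0.01$ in the probability of any event determined by $(\mathcal R,\Pi,W_p,F_p)$, we may assume that the output is generated from $(\mathcal R,W_p)$ and fresh randomness. We call this the \emph{ideal experiment}.

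\medskip\noindent\emph{Estimating.} Guess $\theta=1$ if and only if the output exceeds $\alpha k_0$. By Lemma~\ref{lem:gap}, the probability that the algorithm succeeds but the guess is wrong is at most $0.01$. By Claim~\ref{clm:basic}(d), $\theta$ is independent of $(\mathcal R,W_p)$, so in the ideal experiment the guess is right with probability $1/2$. The success probability is at most $0.5+0.01+0.01$.

\medskip\noindent\emph{Finding.} Apply Lemma~\ref{lem:trap} with $c^\star$ equal to the private share of $v_p$. Suppose both of its conclusions hold and the algorithm succeeds. Then the output is a cover with at most $K$ sets. No special set meets $\Ustar$, so the following event occurs:
\begin{center}
at least $\lambda a_{p+1}$ elements of $U'$ escape the output, and none of them lies in $\Ustar$.
\end{center}
The set $U'$, the envelopes and the names of the special sets are determined by $(\mathcal R,W_p)$, and $\Ustar$ is determined by $(\mathcal R,W_p,F_p)$. By Claim~\ref{clm:basic}(d), given $(\mathcal R,W_p)$, each element of $U'$ lies in $\Ustar$ independently with probability $1/(4a_{p+1})$. In the ideal experiment, the event therefore has probability at most $e^{-\lambda/4}=e^{-5}$. The success probability is at most $e^{-5}+0.01+0.01$.
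\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For adversarial order, let $q=1$ and put the sets of layer $\ell$ in segment $\ell$, with the backup and empty sets placed anywhere. Then $\phi(\sigma)=0$.

For random order, let $q=\lceil(p+1)\ln(100(p+1))\rceil$. Assign each set to an independent uniform segment, and order each segment uniformly. The resulting order is a uniformly random permutation, and
\[
\EX\,\phi(\sigma)=(p+1)\Big(1-\frac1{p+1}\Big)^q\le0.01 .
\]

Suppose $s\le c_0mt/(p^5q)$. For every $\sigma$, the success probability is at most $0.52+\phi(\sigma)$. This follows from Lemma~\ref{lem:reduction} when $\phi(\sigma)\le1/2$, and is trivial otherwise. So in both settings the algorithm succeeds with probability at most $0.53<2/3$. We conclude that $s=\Omega(mt/(p^5q))$.

It remains to translate the parameters. Let $\kappa=3\cdot4^q$, so that $n_0\ge\nb/\kappa^{p+1}$. We have $\beta\le62\alpha q(p+1)$. Also $\kappa=12$ for adversarial order, and $\kappa=(2p)^{O(p)}$ for random order. For large enough $C$, it follows that $\kappa\beta\le\gamma$ in both settings. The hypothesis $\gamma^{p+1}\le\nb$ then gives the assumption $\beta^{p+1}\le n_0$ of Section~\ref{sec:dist}. Moreover,
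\[
\Find_p(n_0,\beta)\ge\frac{\Find_p(\nb,\kappa\beta)}\kappa\ge\frac{\Find_p(\nb,\gamma)}\kappa,
\]
and the same inequalities hold for $\Est_p$. Substituting for $t$ proves the theorem.
\end{proof}

\subsection{Matching Algorithms}\label{sec:upper}

We now prove Theorem~\ref{thm:upper}, so $\beta$ denotes the parameter of that theorem. The algorithms use the threshold passes of~\cite{CW16} and the element sampling of~\cite{DIMV14,HIMV16,Assadi17}. As in~\cite{HIMV16}, a single pass does both. For odd $p$, the space of Schedule~2 below is that of the estimator in~\cite{AS26}, where the number of passes is stated up to a constant factor.

We run the algorithm in parallel for the guesses $k=1,2,4,\ldots$ up to $2n$, and return the best answer among the runs that do not abort. A run keeps a partial solution $\sol$, initially empty, and a set $U$, initially $[n]$. Let $t$ be $\Find_p(n,\beta)$ or $\Est_p(n,\beta)$, according to the problem. The assumption $\beta\le n^{1/(p+1)}$ implies $t\ge1$.

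\begin{tbox}{Algorithm 1.} The three kinds of passes, for a guess $k$.
\begin{itemize}
\item $\textsc{Greedy}(u)$. Abort if $|U|>u$. Whenever a set $S$ with $|S\cap U|\ge u/(\beta k)$ arrives, add it to $\sol$ and remove its elements from $U$.
\item $\textsc{Sample}(u,u')$. Mark each element of $U$ independently with probability $\rho=\min\{1,4k\ln m/u'\}$, and run $\textsc{Greedy}(u)$. When a set $S$ is not added, store the marked elements of $S\cap U$, and abort if there are more than $12t\ln m$ of them. After the pass, find a smallest collection that covers the marked elements still in $U$. Abort if it has more than $k$ sets, and otherwise add it to $\sol$.
\item $\textsc{Update}$. Remove from $U$ all elements covered by $\sol$.
\end{itemize}
\end{tbox}

\begin{lemma}\label{lem:steps}
Suppose $u/u'\le\beta t$.
\begin{enumerate}[(a)]
\item $\textsc{Greedy}(u)$ adds at most $\beta k$ sets. If $\opt\le k$, it leaves $|U|\le u/\beta$.
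\item With probability $1-O(m^{-3})$, the pass $\textsc{Sample}(u,u')$ respects its storage limit and, unless it aborts, leaves at most $u'$ elements uncovered by $\sol$.
\item The collection found at the end of $\textsc{Sample}(u,u')$ has at most $\opt$ sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Each set added by $\textsc{Greedy}(u)$ removes at least $u/(\beta k)$ of at most $u$ elements. Afterwards every input set has fewer than $u/(\beta k)$ elements in $U$, and $\opt$ input sets cover $U$. This proves (a). Part (c) holds because an optimal cover covers the marked elements.

For (b), the greedy choices do not depend on the marks. The expected number of elements stored for one set is at most $\rho u/(\beta k)\le4t\ln m$. By Proposition~\ref{prop:chernoff}, it exceeds the limit with probability at most $m^{-4}$. If $\rho=1$, no element remains uncovered. Otherwise, fix a collection of at most $k$ sets that misses more than $u'$ elements of the final $U$. It covers the marked elements with probability at most $e^{-\rho u'}=m^{-4k}$. There are at most $2m^k$ such collections, and union bounds finish the proof.
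\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We use three schedules.

\emph{Schedule 1 (finding).} If $p$ is odd, let $u_0=n$. If $p$ is even, run $\textsc{Greedy}(n)$ and let $u_0=n/\beta$. Put $D=u_0^{1/r}$ and $u_j=u_0/D^j$. Run $\textsc{Sample}(u_{j-1},u_j)$ for $j=1,\ldots,r$, with an $\textsc{Update}$ between consecutive calls, and return $\sol$. Here $D/\beta=\Find_p(n,\beta)$. Since $u_r=1$, the last call has $\rho=1$, so $\sol$ is a cover.

\emph{Schedule 2 (estimating).} Do the same with $D=(u_0/\beta)^{1/r}$, so that $u_r=\beta$, and return $|\sol|+\beta$. Here $D/\beta=\beta(n/\beta^{p+2})^{1/r}$.

\emph{Schedule 3 (estimating).} Run $\textsc{Greedy}(n/\beta^j)$ for $j=0,\ldots,p-2$, then run $\textsc{Sample}(n/\beta^{p-1},\beta)$, and return $|\sol|+\beta$. In the last pass, $u/(\beta u')=n/\beta^{p+1}$.

For estimating, use whichever of Schedules 2 and 3 attains the minimum in $\Est_p(n,\beta)$. Each schedule makes exactly $p$ passes, and each call to $\textsc{Sample}$ has $u/u'=\beta t$. With high probability, Lemma~\ref{lem:steps}(b) holds in all calls of all runs, and we assume that it does.

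A run that does not abort returns either a cover or an upper bound on $\opt$. In the second case, this is because at most $\beta$ elements are uncovered and each needs at most one more set. By Lemma~\ref{lem:steps}, the run with $\opt\le k<2\,\opt$ does not abort, and the size of its answer is at most
\[
r\cdot\opt+p\beta k+\beta\le(r+3p\beta)\cdot\opt .
\]
Each of the $O(\log n)$ runs uses $\Ot(mt+n)=\Ot(mt)$ space.
\end{proof}

\section{The Tradeoff for Small Approximation Ratios}\label{sec:small}

For $\alpha<r$, the relevant obstruction is that of~\cite{Assadi17}, where the exponent is stated as $1/\alpha$. The same construction gives $1/\lfloor\alpha\rfloor$, which is what matches the algorithm at non-integer ratios. For completeness we include a short proof, based on the known lower bound for the tribes function.

\begin{proposition}[\cite{JKS03,JKR09}]\label{prop:tribes}
Let $h,t\ge2$. Suppose Alice holds $A_1,\ldots,A_h\subseteq[t]$ and Bob holds $B_1,\ldots,B_h\subseteq[t]$. Deciding whether $A_i\cap B_i\ne\emptyset$ for all $i$, with any constant error below $1/2$, requires $\Omega(ht)$ bits of randomized communication.
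\end{proposition}

\begin{proposition}\label{prop:floor}
Let $\alpha\ge1$, $j=\lfloor\alpha\rfloor$ and $m\ge n\ge2$, and suppose $\nb^{1/j}\ge540$. Every $p$-pass algorithm that $\alpha$-estimates set cover uses $\Omega(m\nb^{1/j}/p)$ space.
\end{proposition}

\begin{proof}
Let $h=\lfloor m/2\rfloor$ and $t=\lfloor\nb^{1/j}/270\rfloor$. Given an instance of Proposition~\ref{prop:tribes}, the players publicly sample uniform functions $f_1,\ldots,f_h:[n]\to[3t]$. Alice and Bob respectively form the sets
\[
S_i=\{y:f_i(y)\notin A_i\cup(t,2t]\},\qquad T_i=\{y:f_i(y)\notin B_i\cup(2t,3t]\},
\]
and add one empty set if $m$ is odd. The instance is feasible except with probability $n(2/3)^h$. If some $A_i\cap B_i$ is empty, then $\opt\le2$.

Suppose instead that all pairs intersect. A single set misses a given element with probability at least $1/3$, and a pair $S_i,T_i$ misses it with probability at least $1/(3t)$. A collection of at most $2j+1$ sets contains at most $j$ pairs. So it misses each element independently with probability at least $3^{-(2j+1)}t^{-j}\ge10j\ln m/n$. There are at most $m^{6j}$ such collections. Hence, with probability at least $1-m^{-4j}$, we have $\opt\ge2j+2>2\alpha$.

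An $\alpha$-estimate separates the two cases, and simulating the algorithm costs at most $2ps$ bits. Proposition~\ref{prop:tribes} gives $ps=\Omega(ht)$.
\end{proof}

\begin{corollary}\label{cor:const}
Fix an integer $p\ge1$ and a real $\alpha\ge1$ with $\alpha\notin\{2,\ldots,\lceil p/2\rceil\}$. For $n\le m\le\mathrm{poly}(n)$, both $\alpha$-approximating and $\alpha$-estimating set cover in $p$ passes have space complexity $\Tht(mn^{1/j})$, where $j=\min\{\lfloor\alpha\rfloor,\lceil p/2\rceil\}$.
\end{corollary}

\begin{proof}
The size of an $\alpha$-approximate cover is an $\alpha$-estimate, so the lower bound for both problems follows from Theorem~\ref{thm:lower}(ii) and Proposition~\ref{prop:floor}. If $j=1$, storing the input gives the upper bound. Otherwise $\alpha>j$, and we apply Theorem~\ref{thm:upper}(i) with $2j-1\le p$ passes and $\beta=(\alpha-j)/(3p)$.
\end{proof}

\appendix
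\section{Tools from Information Theory}\label{app:info}

The following facts are standard; see~\cite{CT06}.

\begin{fact}\label{fact:basic}
Mutual information is nonnegative and satisfies the chain rule
\[
\II(A,B:C\mid D)=\II(A:C\mid D)+\II(B:C\mid A,D).
\]
If $A$ has at most $L$ bits, then $\II(A:C\mid D)\le L$. If $A'$ is generated from $(A,D)$ and fresh randomness, then $\II(A':C\mid D)\le\II(A:C\mid D)$. Applying the same kernel to two random variables does not increase their total variation distance.
\end{fact}

\begin{fact}\label{fact:increase}
If $A$ and $D$ are independent given $C$, then $\II(M:A\mid C)\le\II(M:A\mid C,D)$. Consequently, if $A_1,\ldots,A_k$ are independent given $C$, then $\sum_i\II(M:A_i\mid C)\le\II(M:A_1,\ldots,A_k\mid C)$.
\end{fact}

\begin{proof}
By the chain rule, $\II(M:A\mid C)\le\II(M,D:A\mid C)=\II(D:A\mid C)+\II(M:A\mid C,D)$, and $\II(D:A\mid C)=0$. For the second statement, apply the first with $A=A_i$ and $D=(A_1,\ldots,A_{i-1})$, and sum over $i$.
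\end{proof}

\begin{fact}[Pinsker's inequality]\label{fact:pinsker}
Let $\nu_Z$ and $\nu_{Z,A}$ be the laws of $M$ given $Z$ and given $(Z,A)$. Then $\EX\,\|\nu_{Z,A}-\nu_Z\|\le\sqrt{\II(M:A\mid Z)/2}$.
\end{fact}

\end{document}
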